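\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{The surface area measures of unbounded convex sets\\ do not form a Borel set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Sd}{{\mathbb S}^{d-1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Dc}{\mathcal{D}}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
By Minkowski's existence theorem, the surface area measures of convex bodies are characterized by a few simple conditions. We show that no theorem of this kind exists for unbounded convex sets in $\R^d$, $d\ge 3$. The surface area measures of the closed convex sets with recession cone $C$ form a complete analytic set if $C$ is a ray, and also if $d\ge 4$ and $C$ is any pointed polyhedral cone with interior points. Hence they cannot be described by Borel conditions, even if these are imposed for all members of a Polish space of test objects. The same holds for the Gauss curvatures of complete smooth convex hypersurfaces, and for the smooth positive functions $f$ on $\R^n$, $n\ge 2$, for which $\det D^2u=f$ has an entire convex solution.
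\end{abstract}

\section{Introduction}\label{sec1}

Let $K$ be a closed convex set with interior points in Euclidean space $\R^d$, with origin $o$ and unit sphere $\Sd$. For a Borel set $\omega\subseteq\Sd$, let $\tau(K,\omega)$ consist of the boundary points of $K$ having an outer unit normal vector in $\omega$. The surface area measure of $K$ is $S_{d-1}(K,\omega):=\Ha^{d-1}(\tau(K,\omega))$, where $\Ha^{d-1}$ is the Hausdorff measure. Minkowski's theorem identifies the measures that arise from bounded sets: they are the finite measures with centroid $o$ whose support spans $\R^d$ (see \cite[Sect.~8.2]{Sch14}). This paper is about the same question for unbounded sets.

Let $C\neq\{o\}$ be a pointed closed convex cone, $C^\circ$ its polar cone, and $\Omega_C:=\Sd\cap\inn C^\circ$. If $K$ has recession cone $C$, then $S_{d-1}(K,\cdot)$ is concentrated on the closure of $\Omega_C$ and is finite on compact subsets of $\Omega_C$. Let $\M(\Omega_C)$ be the space of locally finite Borel measures on $\Omega_C$ with the vague topology. We extend such measures by zero to $\Sd$ and put
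$$ \Sc_C:=\{\varphi\in\M(\Omega_C): \varphi=S_{d-1}(K,\cdot)\text{ for some $K$ with recession cone $C$}\}. $$
To describe $\Sc_C$ is the Minkowski problem for complete noncompact convex hypersurfaces. In its smooth version, one asks which positive functions on $\Omega_C$ are the Gauss curvature of such a hypersurface, as a function of the normal. For $d=2$, an integration shows that $\varphi\in\Sc_C$ if and only if $\varphi$ is infinite near both ends of the arc $\Omega_C$.

In higher dimensions the subject goes back to Alexandrov's theorems on unbounded polyhedra \cite[Sects.~7.3, 7.4]{Ale05}. Sufficient conditions in the smooth case were given by Pogorelov \cite{Pog80} and by Chou and Wang \cite{CW95}; see also Huang and Liu \cite{HL21}. If $C$ is a ray, then $\Omega_C$ is an open halfsphere, and one is led to the equation
\begin{equation}\label{1.1}
\det D^2u=f\quad\text{in }\R^n,\qquad n=d-1.
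\end{equation}
Entire convex solutions of (\ref{1.1}) were obtained by Chou and Wang \cite{CW96} if $f$ lies between two positive constants, by Jian and Wang \cite{JW14} under a doubling condition, and by Jin, Tu and Xiong \cite{JTX26} for finite perturbations of Lebesgue measure ($n\ge3$).

If $C$ has interior points, one may also prescribe the measure on $\Omega_C$ only and add a boundary condition. A closed convex set $K\subseteq C$ is $C$-asymptotic if the distance from $x\in\bd C$ to $K$ tends to zero as $\|x\|\to\infty$. Schneider \cite{Sch18,Sch21} proved that every finite measure on $\Omega_C$ belongs to such a set. He also found a necessary growth condition, which refuted a statement of Alexandrov, and raised the question of necessary and sufficient conditions. Semenov and Zhao \cite{SZ24} answered it for $d=2$ and proved uniqueness in all dimensions.

We show that, without a boundary condition, the search for an analogue of Minkowski's conditions cannot succeed. To state this precisely, we recall some notions from \cite{Kec95}. A subset of a Polish space, such as $\M(\Omega_C)$ or $C^\infty(\Omega_C)$, is {\em analytic} if it is a continuous image of a Borel subset of a Polish space, and {\em coanalytic} if its complement is analytic. An analytic set is {\em complete} if every analytic subset of $\N^\N$ is its preimage under some continuous map. A complete analytic set is not coanalytic, and in particular not Borel.

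\begin{theorem}\label{T1}
Suppose that $d\ge3$ and $C$ is a ray, or that $d\ge4$ and $C$ is a pointed polyhedral cone with interior points. Then $\Sc_C$ is a complete analytic subset of $\M(\Omega_C)$. Likewise, the positive functions that are the Gauss curvature of a complete $C^\infty$ convex hypersurface with spherical image $\Omega_C$ form a complete analytic subset of $C^\infty(\Omega_C)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $n\ge2$. The set of positive functions $f\in C^\infty(\R^n)$ for which {\rm (\ref{1.1})} has a convex solution $u\in C^\infty(\R^n)$ is complete analytic.
\end{theorem}

Conditions on moments, on growth, or on the convergence of integrals define Borel sets, and so do all countable combinations of them. A condition of the form `$F(\varphi,L)\le0$ for all $L$', where $F$ is a Borel function and $L$ runs through a Polish space (of convex bodies, closed sets, test functions, or sequences of these), defines a coanalytic set. Thus no criterion of either kind is necessary and sufficient for solvability. In the sense of this hierarchy, the assertion that a solution exists has no simpler equivalent.

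Both theorems are derived from the next one. A {\em tree} is a nonempty set of finite sequences of positive integers which is closed under taking initial segments. With the product topology, the trees form a compact metrizable space. Those with an infinite branch form a complete analytic set \cite[(27.1)]{Kec95}, and reduction from this set is the standard way of proving completeness.

\begin{theorem}\label{T3}
Let $C$ be as in Theorem \ref{T1}. There is a continuous map $T\mapsto\varphi_T$ from the trees to $\M(\Omega_C)$ such that
$$ \varphi_T\in\Sc_C\iff T\text{ has an infinite branch}. $$
The measures $\varphi_T$ can be chosen discrete. They can also be chosen with positive densities that depend continuously on $T$ in $C^\infty(\Omega_C)$, and then the solutions can be chosen smooth, with spherical image $\Omega_C$.
\end{theorem}

The idea of the proof is to prescribe facets whose areas increase very rapidly. Suitable sublevel sets of the support function of any solution are then close to polytopes which have their vertices among the given normals and contain no normal of a large facet in the interior. This turns the Minkowski problem into a question about increasing chains of empty polytopes in a discrete set, and there a tree can be encoded.

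Section \ref{sec2} collects the tools. In Section \ref{sec3} we carry out the reduction to chains. The discrete sets are constructed in Section \ref{sec4} for a ray and in Section \ref{sec5} for polyhedral cones. Section \ref{sec6} completes the proofs and contains some remarks.

\section{Preliminaries}\label{sec2}

Let $C$ be as in Theorem \ref{T1}, and write $\R^d=\R^n\times\R$ in such a way that $(o,1)$ is in the relative interior of $C$. By central projection we identify $\Omega_C$ with
$$ \Omega:=\{x\in\R^n:(x,-1)\in\inn C^\circ\}, $$
which is either $\R^n$ or the interior of a polytope. We write $B(x,r)$ for the closed ball with center $x$ and radius $r$.

For a lower semicontinuous convex function $u:\R^n\to(-\infty,\infty]$, let $u^*$ be the conjugate function and $\partial u$ the subdifferential. The Monge--Amp\`ere measure $Mu(E)$ of a Borel set $E\subseteq\R^n$ is the Lebesgue measure of $\partial u(E)$. If $K$ has recession cone $C$ and support function $h(K,\cdot)$, then $u(x):=h(K,(x,-1))$ satisfies $\Omega\subseteq\dom u\subseteq\cl\Omega$, and $K$ is the epigraph of $u^*$. Projection to $\R^n$ shows that on the open lower halfsphere $S_{d-1}(K,\cdot)$ corresponds to the measure $(1+\|x\|^2)^{1/2}Mu$.

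Let $\mu$ be a locally finite measure on $\Omega$, extended by zero, and let $\varphi\in\M(\Omega_C)$ correspond to $(1+\|x\|^2)^{1/2}\mu$. A {\em solution} for $\mu$ is a lower semicontinuous convex function $u$ with $\Omega\subseteq\dom u\subseteq\cl\Omega$ and $Mu=\mu$ on all of $\R^n$. It is {\em tame} if $u^*$ is finite and $\partial u^*(y)\subset\Omega$ for all $y\in\R^n$. In that case all outer unit normal vectors of the epigraph of $u^*$ lie in $\Omega_C$. Hence
\begin{equation}\label{2.1}
\mu\text{ has a tame solution}\ \Longrightarrow\ \varphi\in\Sc_C\ \Longrightarrow\ \mu\text{ has a solution}.
\end{equation}
If $\mu$ has a positive $C^\infty$ density and $u$ is a tame solution, then the contact sets $\partial u^*(y)$ are compact subsets of $\Omega$. By Caffarelli's theorem \cite{Caf90} they are points. So $u$ is strictly convex, hence of class $C^\infty$ in $\Omega$ (see \cite{Fig17}), and the graph of $u^*$ is a complete smooth hypersurface of positive curvature with spherical image $\Omega_C$.

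We use the following standard facts from \cite[Ch.~2]{Fig17}. Monge--Amp\`ere measures converge vaguely on an open set where the convex functions converge locally uniformly. If $u,v$ are continuous convex functions on a convex body $P$, with $Mu\le Mv$ in $\inn P$ and $u\ge v$ on $\bd P$, then $u\ge v$ (comparison principle).

Let $P$ be an $n$-polytope, $g$ a real function on its vertices, and $\bar g$ the largest convex extension of $g$ to $P$. Let $\sigma$ be a finite measure. By \cite{Har06}, there is a unique continuous convex function on $P$ which equals $\bar g$ on $\bd P$ and has Monge--Amp\`ere measure $\sigma$ in $\inn P$. We extend it by $\infty$ and denote it by $u[P,g,\sigma]$. The comparison principle and Alexandrov's maximum principle give
\begin{equation}\label{2.2}
\bar g-c\dist(\cdot,\bd P)^{1/n}\le u[P,g,\sigma]\le\bar g\quad\text{on }P,
\end{equation}
where $c$ depends only on $P$ and an upper bound for $\sigma(\inn P)$. From (\ref{2.2}) and uniqueness it follows that
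\begin{equation}\label{2.3}
u[P,g,\sigma_i]\to u[P,g,\sigma]\quad\text{uniformly on }P
\end{equation}
if the $\sigma_i$ have bounded masses and converge to $\sigma$ vaguely in $\inn P$.

We also need epi-convergence of lower semicontinuous convex functions \cite[Ch.~7 and Thm.~11.34]{RW98}. Every sequence has an epi-convergent subsequence. Suppose that $u>-\infty$ is lower semicontinuous and convex, and that $\dom u$ has interior points. Then $u_i$ epi-converges to $u$ if and only if it converges pointwise on a dense subset of $\R^n$. In this case the convergence is locally uniform in $\inn\dom u$, the conjugates $u_i^*$ epi-converge to $u^*$, and $\{u_i\le t\}\to\{u\le t\}$ in the Hausdorff metric if $t>\inf u$ and the latter set is bounded.

The next lemma allows us to place a large mass at a vertex, with little effect on the solution.

\begin{lemma}\label{L1}
Let $P,g,\sigma$ be as above. Let $P'$ be a polytope whose vertex set arises from that of $P$ by replacing one vertex $p$ by a point $v$, and suppose that $p\in\inn P'$. Then there are functions $g_m$ on the vertices of $P'$ such that, as $m\to\infty$, the functions $u_m:=u[P',g_m,\sigma+m\delta_p]$ converge to $u:=u[P,g,\sigma]$ uniformly on $P$, and $u_m^*\to u^*$ locally uniformly.
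\end{lemma}

\begin{proof}
Let $g_m=g$ at the common vertices. By the comparison principle, $u_m(p)$ depends continuously on $b_m:=g_m(v)$, and by (\ref{2.2}) it tends to $\pm\infty$ with $b_m$. We choose $b_m$ so that $u_m(p)=g(p)$. Then $u_m\le\bar g$ on $P$. Since $p\in\inn P'$ and $\partial u_m(p)$ has volume at least $m$, we have $b_m\to\infty$.

Let $\ell$ be an affine function with $\ell\le g$ at the vertices of $P$, and let $\eta>0$. We claim that
\begin{equation}\label{2.4}
u_m>\ell-3\eta\quad\text{on }P'\setminus\inn P,\text{ for all large }m.
\end{equation}
Suppose that the inequality fails at $x_0$. Choose a unit vector $e$ with $\langle e,x-x_0\rangle\le0$ for $x\in P$, put $\Delta:=\diam P'$, and consider the affine functions
$$ A(x):=\ell(x)-2\eta+\langle\xi+se,x-x_0\rangle,\qquad \|\xi\|\le\frac{\eta}{\Delta},\quad 0\le s\le\frac{b_m-\ell(v)}{\Delta}. $$
We have $A\le u_m-\eta$ at $p$ and at the vertices of $P'$, hence also on $\bd P'$, whereas $A(x_0)>u_m(x_0)$. So $u_m-A$ attains its minimum in $\inn P'\setminus\{p\}$. The gradients of all these $A$ therefore lie in a set of volume at most $\sigma(\R^n)$. This bounds $b_m$, independently of $x_0$, and proves (\ref{2.4}).

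The function $\bar g$ is the maximum of finitely many such $\ell$. Hence $u_m\to u$ uniformly on $\bd P$, and by the comparison principle on $P$. At a point outside $P$, the value of $\ell$ can be arbitrarily large, so $u_m\to\infty$ there. Thus $u_m$ epi-converges to $u$. Since $u^*$ is finite, the last assertion follows.
\end{proof}

Finally, we number the finite sequences of positive integers, called {\em nodes}, so that each comes after its parent, and identify each node with its number. The root is $1$, and trees are subsets of $\N$. The length of the node $j$ is denoted by $|j|$; thus $|j|\le j-1$. Two nodes are {\em comparable} if one is an initial segment of the other.

\section{A necessary and a sufficient condition}\label{sec3}

Let $(p_i)_{i\in\N}$ be a sequence in $\Omega$, repetitions allowed, which eventually leaves every compact subset of $\Omega$. Let $Z_k$ be the closure of $\{p_i:i\ge k\}$ in $\R^n$. Let $J_0\subseteq\N$, and let $B\subset\Omega$ be a convex body with interior points. We call these data {\em admissible} if for each $k$ there is a compact set $Q_k$ with $B\subseteq Q_k\subset\Omega$ such that the following holds.

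\begin{enumerate}
\item[(A)] Every closed convex set $D$ with $B\subseteq D\subseteq\cl\Omega$ and $p_i\notin\inn D$ for all $i\in J_0$, $i\ge k$, is bounded. If, moreover, its extreme points lie in $Z_k$, then $D\subseteq Q_k$.
\end{enumerate}

Admissible data are fixed in this section, and $J$ always denotes a set with $J_0\subseteq J\subseteq\N$. A {\em $k$-hole} for $J$ is a polytope $D\supseteq B$ whose vertices are among the points $p_i$ with $i\in J$, $i\ge k$, and whose interior contains none of these points. By (A), the set $\Dc_k$ of all $k$-holes, for all $J$ together, is finite.

A {\em chain} for $J$ is an increasing sequence $(D_k)_{k\ge k_0}$ with union $\Omega$, where $D_k$ is a $k$-hole for $J$. It is {\em simple} if for each $k\ge k_0$ either $D_{k+1}=D_k$, or else $k\in J$, the point $p_k$ is a vertex of $D_k$ and an interior point of $D_{k+1}$, and the vertex set of $D_{k+1}$ arises from that of $D_k$ by replacing $p_k$ by one new point. For simplices, the passage from $D_{k+1}$ to $D_k$ is the choice of a cell in the familiar pulling subdivision at $p_k$ (see \cite{DRS10}).

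We treat two cases simultaneously. In the {\em discrete case}, $\nu=0$ and $\mu_i=m_i\delta_{p_i}$. In the {\em smooth case}, $\nu$ is a given finite measure on $\Omega$ with a positive $C^\infty$ density, and $\mu_i$ has total mass $m_i$ and a $C^\infty$ density supported in a ball $B(p_i,d_i)\subset\Omega$, where $d_i\to0$. In both cases we put
$$ \mu_J:=\nu+\sum_{i\in J}\mu_i. $$
The sum is locally finite in $\Omega$.

\begin{theorem}\label{T4}
In either case, the measures $\mu_i$ can be chosen so that the following holds for all $J$.
\begin{enumerate}
\item[\rm (a)] If some measure $\mu$ with $\mu_J\le\mu\le2\mu_J$ has a solution, then there is a chain for $J$.
\item[\rm (b)] If there is a simple chain for $J$, then $\mu_J$ has a tame solution.
\end{enumerate}
\end{theorem}

Part (a) rests on a compactness argument.

\begin{lemma}\label{L2}
Let $k\in\N$ and $L,\eta,t_0>0$. There is a number $N\ge t_0$ with the following property. Let $u\ge0$ be a lower semicontinuous convex function with $\dom u\subseteq\cl\Omega$ and $u\le k$ on $B$. Suppose that, for some $J$, the measure $Mu$ gives mass at least $N$ to each of the balls $B(p_i,1/N)$ with $i\in J$, $i\ge k$, and mass at most $L$ to the complement of their union. Then, for some $t\in[t_0,N]$, the set $\{u\le t\}$ has Hausdorff distance less than $\eta$ from a $k$-hole for $J$.
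\end{lemma}

\begin{proof}
Suppose that there are counterexamples $u_N,J_N$ for all large integers $N$. Passing to a subsequence, we may assume that $J_N\to J$ in the product topology and that $u_N$ epi-converges to a convex function $u\ge0$ with $u\le k$ on $B$. Put $D:=\cl\dom u$. The measures $Mu_N$ stay bounded on each compact subset of $\inn D$ as $N\to\infty$, hence $p_i\notin\inn D$ for $i\in J$, $i\ge k$. By (A), $D$ is compact.

Let $x$ be an exposed point of $D$, exposed by the unit vector $e$, and let $U$ be an open neighborhood of $x$. There are $x'\in\dom u$ and $\alpha>0$ such that $\langle x'-x'',y\rangle\ge\alpha\|y\|$ for all $x''\in D\setminus U$ and all $y$ in an open cone around $e$. If also $\alpha\|y\|>u(x')$, then all maximizers of $\langle\cdot,y\rangle-u$ lie in $U$, since $u\ge0$. Thus $\partial u^*(y)\subset U$ for all $y$ in a set of infinite volume. Since $u^*$ is finite, $u_N^*\to u^*$ locally uniformly. Hence each such $y$ belongs to $\partial u_N(U)$ for all large $N$, and Fatou's lemma gives $Mu_N(U)\to\infty$. Consequently,
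\begin{equation}\label{3.1}
\text{for all large $N$, the set $U$ meets some $B(p_i,1/N)$ with $i\in J_N$, $i\ge k$.}
\end{equation}
It follows that $x\in Z_k$. By Straszewicz's theorem, all extreme points of $D$ are in $Z_k$, so $D\subseteq Q_k$. For small $U$, only finitely many indices can now occur in (\ref{3.1}). Hence $x=p_i$ for some $i\in J$, $i\ge k$, and $D$ is a $k$-hole for $J$.

Choose $t>\max\{t_0,k\}$ so that $\{u\le t\}$ has distance less than $\eta$ from $D$. For large $N$ the same holds for $\{u_N\le t\}$, a contradiction.
\end{proof}

\noindent{\em Proof of Theorem} \ref{T4}. Choose $\eta_k\downarrow0$ such that $D\in\Dc_k$, $D'\in\Dc_{k+1}$ and $D\subseteq D'+B(o,2\eta_k)$ imply $D\subseteq D'$. Choose $\varepsilon_k>0$ such that
$$ 3\sum_{i\ge k}\varepsilon_i\le\min\{1,\dist(Q_k,\R^n\setminus\Omega)\}\quad\text{for all }k. $$
A {\em $k$-string} is an initial piece $(D_{k_0},\dots,D_k)$ of a simple chain for some $J$, together with the set $\{i\in J:i<k\}$. There are only finitely many $k$-strings. We choose the $\mu_k$ inductively, and at the same time attach to each $k$-string a function of the form
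$$ u_k=u[D_k,g,\sigma_k],\qquad\sigma_k:=\nu+\sum_{i\in J,\,i<k}\mu_i. $$
If $k_0=k$, we take $g=0$. Put $N_0:=0$.

Suppose that $\mu_i$ and $N_i$ are defined for $i<k$, as well as the functions of the $k$-strings. Let $N_k$ be given by Lemma \ref{L2} for
$$ L=2(\nu(\Omega)+m_1+\dots+m_{k-1}),\qquad\eta=\eta_k,\qquad t_0=N_{k-1}+1. $$
We choose $m_k\ge N_k$ and, in the smooth case, $d_k<1/N_k$ so that each extension of a $k$-string to a $(k+1)$-string can be given a function $u_{k+1}$ with
\begin{equation}\label{3.2}
|u_{k+1}-u_k|<\varepsilon_k\text{ on }D_k,\qquad|u_{k+1}^*-u_k^*|<\varepsilon_k\text{ on }B(o,k).
\end{equation}
To see that this is possible, first let $\mu_k=m_k\delta_{p_k}$. If $D_{k+1}=D_k$, then $k\notin J$ or $p_k\notin\inn D_k$, and we can take $u_{k+1}=u_k$. Otherwise Lemma \ref{L1} yields (\ref{3.2}) for all large $m_k$. This fixes $m_k$. In the smooth case, (\ref{2.3}) shows that (\ref{3.2}) is preserved if $d_k$ is then taken small enough.

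(a) Let $u$ be a solution for $\mu$. After subtracting an affine function, $u\ge0$. For all large $k$ we have $u\le k$ on $B$, and Lemma \ref{L2} gives $t_k\in[N_{k-1}+1,N_k]$ and a $k$-hole $D_k$ for $J$ at distance less than $\eta_k$ from $\{u\le t_k\}$. The $t_k$ increase, so $D_k\subseteq D_{k+1}$ by the choice of $\eta_k$. Since $t_k\to\infty$, $\eta_k\to0$ and $u$ is locally bounded in $\Omega$, the convex sets $D_k$ cover $\Omega$.

(b) Let $u_k$ be the functions attached to the initial pieces of a simple chain for $J$. By (\ref{3.2}) they converge locally uniformly in $\Omega$. Hence they epi-converge to a function $u$ with $\Omega\subseteq\dom u\subseteq\cl\Omega$ and $Mu=\mu_J$ in $\Omega$. Again by (\ref{3.2}), $u^*=\lim u_k^*$ is finite. Let $x\in\partial u^*(y)$ and $k\ge\max\{k_0,\|y\|+1\}$. For every unit vector $e$,
$$ \langle x,e\rangle\le u^*(y+e)-u^*(y)\le u_k^*(y+e)-u_k^*(y)+2\sum_{i\ge k}\varepsilon_i\le h(D_k,e)+2\sum_{i\ge k}\varepsilon_i. $$
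Since $D_k\subseteq Q_k$, this implies $x\in\Omega$. In particular, $Mu$ vanishes outside $\Omega$, and $u$ is a tame solution. \hfill$\Box$

\vspace{2mm}

The next two sections prove the following purely geometric statement.

\begin{lemma}\label{L3}
Let $\Omega=\R^n$ with $n\ge2$, or let $\Omega$ be the interior of an $n$-polytope with $n\ge3$. There are admissible data and a continuous map $T\mapsto J(T)\supseteq J_0$ such that, for every tree $T$:
\begin{enumerate}
\item[\rm (a)] if there is a chain for $J(T)$, then $T$ has an infinite branch;
\item[\rm (b)] if $T$ has an infinite branch, then there is a simple chain for $J(T)$.
\end{enumerate}
\end{lemma}

\section{Proof of Lemma \ref{L3} for the whole space}\label{sec4}

The points will be arranged in stages. Each stage forces a hole to be nearly a simplex, and the base hyperplane of this simplex is handed on almost unchanged from one stage to the next. It can move noticeably only where it passes through a gap, and stage $j$ has a gap only if $j\in T$. A chain has to use infinitely many gaps in order to exhaust $\R^n$, and two gaps can be used in succession only if their nodes are comparable.

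We write the points of $\R^n$ as $(y,z)$ with $y\in\R^{n-1}$, $z\in\R$, and call $\{y=o\}$ the axis. Let $e_1,\dots,e_n\in\R^{n-1}$ be unit vectors with $\langle e_i,e_l\rangle=-1/(n-1)$ for $i\ne l$. Let $E_i$ be the halfplane $\{(se_i,z):s\ge0\}$, and put $B:=B(o,20)$.

To each node $j$ we shall assign an affine function
$$ H_j(y,z)=z+b_j-\theta_j\langle e_1,y\rangle,\qquad1\le b_j\le1+|j|, $$
and an interval $I_j=(\theta_j-\iota_j,\theta_j+\iota_j)\subseteq(-1,1)$. For the root, $b_1=1$, $\theta_1=0$ and $\iota_1=1$. For any other node they are defined in the stage of its parent. Put $R_0:=20$ and $r_0:=1$.

\vspace{2mm}

\noindent{\em Construction of stage $j$.} Let $t_j:=(o,2R_{j-1})$. The {\em shadow} of $t_j$ is the open set of all $x$ with $t_j\in\inn\conv(B\cup\{x\})$. It contains the part of the axis above $t_j$. Choose $\kappa\in(0,1/100]$ so small that the shadow is met by every ray from $o$ whose direction $(y,z)$ satisfies $\langle e_i,y\rangle\le\kappa z$ for all $i$. Then choose $\rho_j$ with
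\begin{equation}\label{4.1}
\rho_j\ge4R_{j-1},\qquad\rho_j\ge100\cdot2^j,\qquad\rho_j\iota_j\ge100(r_{j-1}+j),
\end{equation}
and put $r_j:=\rho_j/\kappa$ and $c_j:=(o,-r_j)$. The halfspaces
$$ \{(y,z):\langle e_i,y\rangle\ge\kappa(z+r_j)\},\qquad i=1,\dots,n, $$
have distance greater than $\rho_j/2$ from $o$. Let $O_1,\dots,O_n$ be congruent closed balls in these halfspaces which touch their boundaries at $c_j$. Let $\Lambda_i$ be the arc of $E_i\cap\bd O_i$ which runs upwards from $c_j$ to the point with $s=2\rho_j$. As the common radius tends to infinity, the interiors of the balls increase to the open halfspaces, and $\Lambda_i$ converges, with its tangents, to the segment $z=s/\kappa-r_j$, $0\le s\le2\rho_j$. We can therefore fix the radius so large that the following holds.
\begin{enumerate}
\item[(i)] The arcs $\Lambda_i$ are graphs of one function $z(s)$, with $z'\ge50$, $z(\rho_j/2)\le-10\rho_j$ and $z(2\rho_j)\ge10\rho_j$. The angle between $c_j-t_j$ and $x-t_j$ increases strictly as $x$ runs through $\Lambda_i$.
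\item[(ii)] If $v_i\in\Lambda_i$ are points with $s\ge\rho_j/2$, then $\conv\{t_j,v_1,\dots,v_n\}$ meets $O_i$ only in $v_i$.
\item[(iii)] For some $R$, every ray from $o$ meets the shadow of $t_j$ or some $\inn O_i$ within $B(o,R)$.
\end{enumerate}
For (ii), note that $t_j$ and the $v_l$, $l\ne i$, stay at a positive distance from the $i$th halfspace, so that the tangent hyperplane of $O_i$ at $v_i$ separates them from $O_i$. Property (iii) follows from the choice of $\kappa$ and the compactness of the set of directions.

Let $R_j\ge R+1$ be such that $B(o,R_j)$ contains $t_j$ and the balls $O_i$. We choose finite sets $A_i\subset O_i$, disjoint from the axis, with the following property.
\begin{enumerate}
\item[(iv)] If $D\supseteq B$ is closed and convex and $\inn D$ does not meet $\{t_j\}\cup A_1\cup\dots\cup A_n$, then $D\subseteq B(o,R_j)$ and $\diam(D\cap O_i)\le1$ for all $i$.
\end{enumerate}
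Any sufficiently dense sets will do. Otherwise, counterexamples for denser and denser sets, intersected with $B(o,2R_j)$, would have a limit $D\supseteq B$ whose interior avoids $t_j$ and the balls. This limit would lie in $B(o,R)$ by (iii) and would meet each ball in at most one point, a contradiction.

A {\em track} is a finite sequence of points which subdivides, in the natural order starting with $c_j$, one of the arcs $\Lambda_i$ (the $i$th {\em main track}) or one of the segments from $c_j$ to a point of $A_1\cup\dots\cup A_n$. Both endpoints are included. The {\em mesh} of a track is the largest distance of consecutive points. We choose one track on each of these curves, so that the sum of the meshes is at most $2^{-j}/100$. All tracks lie in $O_1\cup\dots\cup O_n$.

If $H$ is one of the functions $H_l$ with $b_l\le j+1$, then (i) and (\ref{4.1}) show that along $\Lambda_i$
\begin{equation}\label{4.2}
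\frac{dH}{ds}\ge49,\qquad H<-1\text{ for }s\le\rho_j/2,\qquad H>1\text{ for }s=2\rho_j.
\end{equation}
We require that each main track contains the zero of $H_j$ on its arc, and that the first one also contains the point where $H_j=-1$. The zero on $\Lambda_1$ is denoted by $g_j$. The points of the first main track with $-1<H_j<0$ are the {\em gap points}. By (i), deleting them leaves a gap of length at most $2$, which ends at $g_j$.

Let $s_+$ be the parameter $s$ of $g_j$, and $s_-$ that of the zeros of $H_j$ on $\Lambda_2,\dots,\Lambda_n$. The affine function
$$ w_j(y,z):=\frac{(n-1)\langle e_1,y\rangle+s_-}{(n-1)s_++s_-} $$
vanishes at the latter zeros and equals $1$ at $g_j$. For the children $l$ of $j$ we put
$$ H_l:=H_j+\varepsilon_lw_j, $$
where the $\varepsilon_l$ form a strictly monotone sequence in $(1/4,1/2)$. Since $s_\pm\in[\rho_j/2,2\rho_j]$, we have
\begin{equation}\label{4.3}
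\frac1{16n}\le b_l-b_j\le\frac12,\qquad|\theta_l-\theta_j|\le\frac1{\rho_j}<\iota_j.
\end{equation}
We choose the intervals $I_l$ of the children pairwise disjoint and contained in $I_j$. This completes stage $j$. Note that two of the intervals $I_j$, $j\in\N$, intersect only if their nodes are comparable.

\vspace{2mm}

\noindent{\em The data.} The {\em list} of stage $j$ consists of $t_j$, then the main tracks $2,\dots,n$, then the first main track, and then the other tracks. The sequence $(p_i)$ consists of the list of stage $1$ in reverse order, followed by the list of stage $2$ in reverse order, and so on. The points of stage $j$ lie in $B(o,R_j)\setminus B(o,R_{j-1})$. Let $J(T)$ consist of all indices except those of the gap points of the stages $j\in T$, and put $J_0:=J(\N)$. The map $T\mapsto J(T)$ is continuous, and by (iv) the data are admissible.

We shall read chains backwards, and refer to the passage from $D_{k+1}$ to $D_k$ as {\em processing} $p_k$. Thus the stages are processed in decreasing order, each in the order of its list. The hole reached when stage $j$ has been processed is denoted by $D^j$.

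\vspace{2mm}

\noindent{\em Proof of} (a). Let $(D_k)_{k\ge k_0}$ be a chain for $J(T)$. We consider only stages whose indices exceed $k_0$, and we delete the gap points from the tracks of the stages $j\in T$. The {\em base points} of $D_k$ are the points $p_i\in D_k$ with $i\in J(T)$, $i\ge k$, other than the points $t_j$. Every base point of $D_k$ is $p_k$ or a base point of $D_{k+1}$.

Fix a stage $m$. By (iv), the vertices of $D^m$ other than $t_m$ are base points, and all base points lie in $n$ sets of diameter at most $1$. Hence there is an affine function $\lambda=\lambda_m$, with gradient of length one, such that $|\lambda|\le1$ at the base points of $D^m$. We choose its sign so that $\lambda(t_m)\ge0$. Since $B\subseteq D^m$, it follows that
\begin{equation}\label{4.4}
\lambda\ge-1\text{ on }D^m,\qquad\lambda(t_m)>\lambda(o)\ge19.
\end{equation}
In particular, $\lambda$ increases upwards along the axis.

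\begin{lemma}\label{L4}
Let $a_0=c_j,a_1,a_2,\dots$ be a track of a stage $j<m$. Suppose that $\lambda\le\delta$ at all base points just before this track is processed, where $\delta\le6$. Then $\lambda(c_j)\le\delta$, and $\lambda(a_i)\le\delta$ whenever $a_{i+1}$ lies in the hole obtained by processing $a_i$.
\end{lemma}

\begin{proof}
Let $D$ be the hole obtained by processing $a_i$, and suppose that $i=0$ or $a_{i+1}\in D$. We prove $\lambda(a_i)\le\delta$ by induction on $i$. Write $t:=t_j$. Since $t\notin\inn D$, no $t_l$ with $l>j$ lies in $D$. So the vertices of $D$ are among $t,a_0,\dots,a_i$ and the points of a finite set $Y\subset D$ on which $\lambda\le\delta$. We have $\lambda(a_0)<\lambda(o)$. If $a_l\in D$ with $1\le l\le i$, then $\lambda(a_l)\le\lambda(a_{l-1})+2\le8$ by the induction hypothesis. As the maximum of $\lambda$ on $D$ exceeds $\lambda(o)$, the point $t$ is a vertex of $D$, and $\lambda(t)>\delta$.

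The cone $N:=\pos(D-t)$ is therefore pointed, and $a_0-t\in\inn N$ since $o\in\inn D$. The track lies in a halfplane bounded by the axis, and its angle with $a_0-t$, seen from $t$, increases strictly and stays below $\pi$. Hence, if $i\ge1$, the vectors $a_1-t,\dots,a_i-t$ are positive combinations of $a_0-t$ and $a_{i+1}-t\in N$, and so lie in $\inn N$. It follows that $N=\pos(Y-t)$. The ray from $t$ through $a_i$ thus meets $\conv Y$ in a point $x$, and the points strictly between $t$ and $x$ are interior points of $D$. Since $a_i\notin\inn D$ and $\lambda$ decreases along this ray, we get $\lambda(a_i)\le\lambda(x)\le\delta$.
\end{proof}

Call stage $j$ {\em active} if $j\in T$ and $g_j$ lies in the hole obtained by processing $g_j$ as a point of the first main track. This notion does not depend on $m$. By Lemma \ref{L4}, processing a track raises the upper bound for $\lambda$ at the base points by at most the mesh originally chosen, except for the first main track of an active stage, which raises it by at most $2$. We start with the bound $1$, and all the meshes add up to less than $1$. So the bound $6$ remains valid until we reach the first main track of a third active stage.

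There are infinitely many active stages. Indeed, if no stage from $j$ on were active, then $\lambda_m(c_j)\le6$ for all $m>j$. By (\ref{4.4}), no $D^m$ would contain $B(c_j,8)$, although the chain exhausts $\R^n$.

Let $j<l$ be large consecutive active stages, and take $\lambda=\lambda_{l+1}$. Then $\lambda(c_{j-1})\le6$, and $-1\le\lambda\le6$ at $g_j$ and at $g_l$. Write $\lambda(se_1,z)=\lambda(o)+\xi s+\alpha z$. The first inequality gives
$$ \alpha r_{j-1}\ge\lambda(o)-6\ge\tfrac12(\lambda(o)+1). $$
For $i\in\{j,l\}$ we have $g_i=(se_1,\theta_is-b_i)$ with $s\ge\rho_i/2$, and
$$ |s(\xi+\alpha\theta_i)-\alpha b_i|=|\lambda(g_i)-\lambda(o)|\le\lambda(o)+1\le2\alpha r_{j-1}. $$
With (\ref{4.1}) this yields
$$ \Big|\theta_i+\frac\xi\alpha\Big|\le\frac{4r_{i-1}+2b_i}{\rho_i}<\iota_i. $$
Thus $-\xi/\alpha\in I_j\cap I_l$, so $j$ is an initial segment of $l$. All large active stages therefore lie on one infinite branch of $T$.

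\vspace{2mm}

\noindent{\em Proof of} (b). Fix an infinite branch of $T$. For $j\in\N$, let $j^*$ be its first node with $j^*\ge j$. Then $b_{j^*}\le j$, and $b_{j^*}\to\infty$ by (\ref{4.3}). A simplex $\conv\{t_j,v_1,\dots,v_n\}$ is {\em good for stage $j$} if each $v_i$ is a point of the $i$th main track of that stage, is not a gap point, and satisfies
$$ 0\le H_{j^*}(v_i)\le\gamma_j:=2^{-j}/10. $$
We claim that, starting from a simplex that is good for stage $j+1$, stage $j$ can be processed by steps as in a simple chain, so that no processed point with index in $J(T)$ remains in the interior and the result is good for stage $j$.

Put $l:=(j+1)^*$ and $H:=H_l$. First, $t_j$ is an interior point of the given simplex, and we let it replace $t_{j+1}$. Suppose that we have arrived at the $i$th main track with a simplex $S$ having the vertex $t_j$ and one further vertex in each of $E_1,\dots,E_n$, and that $0\le H\le\gamma$ at these $n$ vertices, where $\gamma\le\gamma_j$. The set $S\cap E_i$ is a triangle whose relative interior lies in $\inn S$. Its vertices are $t_j$, where $H\ge40$, a point of the axis with $0\le H\le\gamma$, and the old vertex $v_i$, where $s\ge\rho_{j+1}/2\ge4\rho_j$. Hence the points of $\Lambda_i$ with $\gamma<H\le1$ lie in $\inn S$, and those with $H\le0$ do not. We let the first undeleted point of the track that lies in $\inn S$ replace $v_i$. By the angle property in (i), the later points of the track are outside the new simplex.

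If $i\ge2$, the new vertex satisfies $0<H\le\gamma+2\eta$, where $\eta$ is the mesh of the track. The same is true if $i=1$ and $j$ is not on the branch. For then $j$ and $l$ are incomparable, so $|\theta_l-\theta_j|\ge\iota_j$, and at every gap point
$$ |H-H_j|\ge\iota_j\rho_j/2-(j+1)>2. $$
Thus no gap point has $0\le H\le1$. In this case $j^*=l$, and the resulting simplex is good since $\gamma_{j+1}+2^{-j}/50\le\gamma_j$.

Now let $j$ be on the branch. Then $j^*=j$, the node $l$ is a child of $j$, and $H=H_j+\varepsilon_lw_j$. On the first main track, the points before the gap have $H\le-1+\varepsilon_l<0$, the gap points are deleted, and $H(g_j)=\varepsilon_l\in(1/4,1/2)$. So the new vertex $v_1$ is $g_j$, where $H_j=0$. On $\Lambda_i$ with $i\ge2$, both $H$ and $w_j$ vanish at $s_-$. By (\ref{4.2}), the new vertex $v_i$ has $0\le s-s_-\le1$, hence $0\le H_j(v_i)-H(v_i)\le1/\rho_j$. The simplex is good, since $\gamma_{j+1}+2^{-j}/50+1/\rho_j\le\gamma_j$.

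In both cases the remaining tracks avoid the interior of the simplex, by (ii). This proves the claim.

A simplex that is good for stage $j$ contains $t_j$ and the $n$ points with $y=\rho_je_i/4$ and $H_{j^*}=1$. Since $H_{j^*}(o)=b_{j^*}\to\infty$, $H_{j^*}(t_j)\ge2b_{j^*}$ and $|\theta_{j^*}|<1$, it contains a ball with center $o$ whose radius tends to infinity with $j$. In particular, it contains $B$ if $j\ge j_0$, say. For each $j>j_0$ on the branch, $t_j$ and the zeros of $H_j$ on the arcs $\Lambda_i$ span a good simplex, which is a hole by (ii). Applying the claim repeatedly, down to stage $j_0$, we obtain arbitrarily long finite sequences of holes, all beginning at the same index, whose steps are those of a simple chain and in which every $D^j$ is good. Since the sets $\Dc_k$ are finite, K\"onig's lemma gives an infinite such sequence. Its union is $\R^n$, so it is a simple chain for $J(T)$. \hfill$\Box$

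\section{Proof of Lemma \ref{L3} for polytopes}\label{sec5}

Here each node is represented by a row of points converging to an edge of $\cl\Omega$. The longer the node, the closer its row comes to one endpoint of this edge. A chain must approach that endpoint, and it will only be able to do so along a branch.

We identify each $x\in\cl\Omega$ with the ray through $(x,-1)$, and represent it by any nonzero vector of this ray. Then $\cl\Omega$ corresponds to $C^\circ$, and convex hulls correspond to positive hulls. Let $z_0,\dots,z_r$ generate the extreme rays of $C^\circ$, where $z_0,z_1$ span a two-dimensional face $F$. Choose linear functionals $\chi,\zeta,f_1,f_2$, nonnegative on $C^\circ$, whose zero sets in $C^\circ$ are $\pos\{z_1\}$, $\pos\{z_0\}$, $F$ and $F$, respectively. Since $d\ge4$, we can take $f_1,f_2$ linearly independent. We normalize so that $\zeta(z_1)=1$ and $\chi(z_m)=1$ for $m\ne1$.

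Choose $z^*\in\inn C^\circ$ with $\chi(z^*)=1$, and scale $f:=(f_1,f_2)$ so that $\|f(z^*)\|=1$. Since $\chi,f_1,f_2$ are independent, there is a two-dimensional subspace of $\ker\chi$ which contains $z^*-z_0$ and on which $f$ is injective. Let $\gamma(\theta)$ be its point with $f(\gamma(\theta))=(\cos\theta,\sin\theta)$. There is a nondegenerate compact interval $I\subset(0,\pi/2)$ with $z_0+\gamma(I)\subset\inn C^\circ$. For $\theta\in I$ we put
$$ f_\theta:=f_1\cos\theta+f_2\sin\theta,\qquad a(\alpha,\rho,\theta):=z_0+\alpha z_1+\rho\gamma(\theta). $$
For $\alpha\ge0$ and $0<\rho\le1$, the point $a(\alpha,\rho,\theta)$ lies in $\Omega$, and $\chi$ takes the value $1$ there.

Let $U_m$ be closed convex neighborhoods of the vertices $z_m$ in $\cl\Omega$, each disjoint from the convex hull of the others. Let $B\subset\Omega$ be a convex body whose interior contains $z^*$, the arc $z_0+\gamma(I)$ and a point of $U_1$. Choose $\alpha_1>0$ and $\rho_1\in(0,1)$ so small that $a(\alpha,\rho,\theta)\in U_0$ for $0\le\alpha\le\alpha_1$, $0\le\rho\le\rho_1$, $\theta\in I$, and that
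$$ \rho_1\zeta(\gamma(\theta))<\alpha_1,\qquad\rho_1\le f_\theta(z_m)\qquad(\theta\in I,\ m\ge2). $$
Put $\alpha_j:=2^{-|j|}\alpha_1$ for each node $j$.

We make two observations. If $0\le\alpha'\le\alpha$ and $0\le\rho'<\rho<1$, then, with $c:=(1-\rho)/(1-\rho')\in(0,1)$,
$$ a(\alpha,\rho,\theta)=c\,a(\alpha',\rho',\theta)+(1-c)(z_0+\gamma(\theta))+(\alpha-c\alpha')z_1, $$
and hence
\begin{equation}\label{5.1}
a(\alpha,\rho,\theta)\in\inn\pos(B\cup\{z_1,a(\alpha',\rho',\theta)\}).
\end{equation}
Secondly, for $\rho\le\rho_1$ the functional $f_\theta-\rho\chi$ is nonnegative at $a(\alpha,\rho,\theta),z_1,\dots,z_r$. Therefore
\begin{equation}\label{5.2}
a(\alpha',\rho',\theta')\notin\pos\{a(\alpha,\rho,\theta),z_1,\dots,z_r\}\quad\text{if }\rho'\cos(\theta-\theta')<\rho.
\end{equation}

\noindent{\em The data.} We choose radii $\rho_1>\rho_2>\dots$ tending to $0$, and for each node $j$ an angle $\theta_j\in\inn I$ and a level $l$ at which it is {\em born}. The root is born at level $1$, and the nodes are born in the order of their numbers, at different levels. Let $\Theta_l$ be the set of nodes born up to level $l$, and put $a_{j,l}:=a(\alpha_j,\rho_l,\theta_j)$ for $j\in\Theta_l$. We call $j\in\Theta_{l+1}$ a {\em successor} of $i\in\Theta_l$ if $j=i$ or $j$ is a child of $i$ born at level $l+1$. The requirements are as follows.
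\begin{enumerate}
\item[(P1)] If $j\in\Theta_{l+1}$ is not a successor of $i\in\Theta_l$, then $\rho_l\cos(\theta_i-\theta_j)<\rho_{l+1}$.
\item[(P2)] If it is a successor, then $a_{i,l}\in\inn\pos(B\cup\{z_1,a_{j,l+1}\})$.
\item[(P3)] If $j$ is a child of $i$, then $\theta_i<\theta_j$, and no node older than $j$ has its angle in $(\theta_i,\theta_j]$.
\item[(P4)] $\alpha_j<\zeta(a_{j,l})<2\alpha_j$ for $j\in\Theta_l$.
\end{enumerate}
Suppose that the nodes before $j$ have been born. We decrease the radius repeatedly, by a fixed factor so close to $1$ that (P1) holds for these nodes, until $\rho_l<1/j$ and $\rho_l\max_I\zeta\circ\gamma<\alpha_j$. After one more such step we let $j$ be born, with $\theta_j$ slightly larger than the angle of its parent. By (\ref{5.1}) and continuity, all requirements are then met.

For $l\ge2$, let $\rho_l^*$ be the largest of $\rho_{l+1}$ and the numbers $\rho_k\cos(\theta_i-\theta_j)$ with $k\in\{l-1,l\}$ and distinct $i,j\in\Theta_k$. By (P1), $\rho_l^*<\rho_l$.

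For $m=1,\dots,r$ we choose points $q_{m,l}\in U_m$ on the open segment from $z^*$ to $z_m$, which move strictly monotonically to $z_m$ as $l\to\infty$. Write $[x]_l:=\inn\pos(B\cup\{q_{1,l},x\})$. By (\ref{5.1}), (\ref{5.2}), (P1), (P2) and compactness, we can take $q_{m,l}$ so close to $z_m$ that the following holds for all $i\in\Theta_l$.
\begin{enumerate}
\item[(Q1)] $a_{i,l}\notin\pos\{x,q_{1,l},\dots,q_{r,l}\}$ if $x=a_{j,l}$ with $j\ne i$, or if $x=a_{j,l+1}$ and $j$ is not a successor of $i$.
\item[(Q2)] $a_{i,l}\in[a_{j,l+1}]_l$ if $j$ is a successor of $i$.
\item[(Q3)] $a_{i,l}\in[a(\alpha,\rho,\theta_i)]_l$ if $l\ge2$, $0\le\alpha\le\alpha_i$ and $0\le\rho\le\rho_l^*$.
\item[(Q4)] $a_{1,l+1}\in[z_0+\alpha z_1]_l$ if $0\le\alpha\le\alpha_1$.
\end{enumerate}
The sequence $(p_i)$ runs through the levels $l=1,2,\dots$, listing at level $l$ first the points $a_{j,l}$, $j\in\Theta_l$, and then $q_{1,l},\dots,q_{r,l}$. Let $J(T)$ consist of the indices of all $q_{m,l}$ and of the $a_{j,l}$ with $j\in T$, and put $J_0:=J(\{1\})$. The map $T\mapsto J(T)$ is continuous.

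To verify (A), let $k$ be an index of level $l$, and let $D$ be as in (A), with its extreme points in $Z_k$. Since $B$ meets $U_1$, some extreme point of $D$ lies in $U_1$, hence on the segment from $q_{1,l}$ to $z_1$. Thus
\begin{equation}\label{5.3}
q_{1,l}\in D.
\end{equation}
Since $q_{m,l+1}\notin\inn D$, neither $z_m$ nor any $q_{m,l'}$ with $l'>l+1$ lies in $D$. Since $a_{1,l+1}\notin\inn D$, it follows from (\ref{5.3}) and (Q4) that $D$ avoids a neighborhood, depending only on $l$, of the segment $\{z_0+\alpha z_1:0\le\alpha\le\alpha_1\}$. Only finitely many points of $Z_k$ remain as possible extreme points, and they lie in $\Omega$. So the data are admissible.

\vspace{2mm}

\noindent{\em Proof of} (a). Given a chain for $J(T)$, let $D^l$ be its member at the first index of level $l$. The minimum of $\zeta/\chi$ on $D^l$ tends to $0$. For large $l$ it is therefore attained at a vertex of the form $a_{j,l'}$ with $j\in T$ and $l'\ge l$. Let $x_1$ be such a vertex, and if $x_s=a_{j_s,l_s}$ is defined, let $x_{s+1}$ be a minimizing vertex of $D^{l_s+1}$. The levels $l_s$ increase, and both $x_s$ and $x_{s+1}$ lie in $D^{l_s+1}$. Hence $\zeta(x_s)$ decreases to $0$. By (P4), $|j_s|$ is nondecreasing and tends to infinity.

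Fix $s$ with $|j_s|\ge1$, and write $j:=j_s$, $j':=j_{s+1}$, $l:=l_s$. We claim that
\begin{equation}\label{5.4}
\text{no $i\in T\cap\Theta_l$ with $|i|\le|j|$ has $\theta_i$ strictly between $\theta_j$ and $\theta_{j'}$.}
\end{equation}
Otherwise the segment from $x_s$ to $x_{s+1}$ would contain a point $a(\alpha,\rho,\theta_i)$ with $\alpha\le\alpha_i$ and
$$ \rho\le\max\{f_{\theta_i}(x_s),f_{\theta_i}(x_{s+1})\}\le\rho^*_{l+1}. $$
By (\ref{5.3}) and (Q3), we would have $a_{i,l+1}\in\inn D^{l+1}$, which is impossible in a hole.

Order the nodes from left to right by their angles. By (P3), each node together with its descendants forms an interval of this order which begins with the node itself, and of two siblings the older one lies to the right. Let $p$ be the parent of $j$, and suppose that $j'$ is not a descendant of $p$. As $|j'|>|p|$, the nodes $p$ and $j'$ are then incomparable. If $j'$ lies to the left of $p$, then $i=p$ violates (\ref{5.4}). If it lies to the right, let $p'$ and $i$ be the distinct siblings which are initial segments of $p$ and $j'$, respectively. Then $i$ is older than $p'$, so $i\in T\cap\Theta_l$. Moreover, $|i|\le|p|<|j'|$ and $\theta_j<\theta_i<\theta_{j'}$, which again violates (\ref{5.4}).

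Thus the parent of $j_s$ is an initial segment of the parent of $j_{s+1}$, for all large $s$. Since $|j_s|\to\infty$, the tree $T$ has an infinite branch.

\vspace{2mm}

\noindent{\em Proof of} (b). Fix an infinite branch of $T$, and let $j(l)$ be its last node in $\Theta_l$. Then $j(l+1)$ is a successor of $j(l)$, and $a_{j(l),l}\to z_0$. We start, at the first index of a large level $l$, with the polytope spanned by
$$ a_{j(l),l},\ q_{1,l},\ \dots,\ q_{r,l}, $$
and let the index increase. On passing the index of $a_{j(l),l}$, we replace this vertex by $a_{j(l+1),l+1}$. On passing that of $q_{m,l}$, we replace it by $q_{m,l+1}$. At the other indices nothing is changed, and we continue in the same way at all later levels.

Each of the resulting polytopes $D_k$ is spanned by one point from each $U_m$, and all these points are vertices. They converge to $z_0,\dots,z_r$, so all $D_k$ contain $B$ if the initial level is large enough. The replaced vertex is an interior point of the new polytope, by (Q2) or by the choice of the $q_{m,l}$. Hence the $D_k$ increase, with union $\Omega$. By (Q1), $p_k\notin\inn D_k$ for every $k$, and consequently $p_i\notin\inn D_k$ for $i\ge k$. So $(D_k)$ is a simple chain for $J(T)$. \hfill$\Box$

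\section{Proofs of Theorems \ref{T1}--\ref{T3}, and remarks}\label{sec6}

Apply Theorem \ref{T4} to the data of Lemma \ref{L3}, and let $\varphi_T$ correspond to $\mu_{J(T)}$. On each compact subset of $\Omega$, the measure $\mu_{J(T)}$ depends on only finitely many nodes. This gives the asserted continuity, in the discrete and in the smooth case. If $T$ has an infinite branch, then $\mu_{J(T)}$ has a tame solution; otherwise it has no solution at all. Together with (\ref{2.1}) and the regularity of tame solutions, this proves Theorem \ref{T3}.

It also shows that the set of trees with an infinite branch is a continuous preimage of each of the three sets in Theorems \ref{T1} and \ref{T2}. It remains to see that these sets are analytic.

The functions $u\in C^\infty(\Omega)$ with positive definite Hessian form a Borel set, on which $u\mapsto\det D^2u$ is continuous. This settles Theorem \ref{T2}. The hypersurface belonging to such a function is complete if and only if its parametrization $x\mapsto(\nabla u(x),\langle x,\nabla u(x)\rangle-u(x))$ is a proper map. This is a Borel condition, so the set of Gauss curvatures is analytic.

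Finally, the sets $K$ with interior points and recession cone $C$ correspond to an open subset of the Polish space of convex functions on $\Omega$, with locally uniform convergence. The restriction of $S_{d-1}(K,\cdot)$ to $\Omega_C$ depends continuously on the function. The measure vanishes outside $\Omega_C$ if and only if
$$ \Ha^{d-1}(U\cap\tau(K,\Omega_C))=\Ha^{d-1}(U\cap\bd K) $$
for all open balls $U$ with center $o$ and integer radius. Both sides are lower semicontinuous in $K$, by the weak continuity of support measures \cite[Sect.~4.2]{Sch14}, applied to the intersection of $K$ with a larger ball. Thus $\Sc_C$ is a continuous image of a Borel set. \hfill$\Box$

\vspace{2mm}

We add three remarks. First, Blaschke addition does not extend to unbounded convex sets in general, although it does to $C$-asymptotic sets \cite{SZ24}. Let $C$ be a ray, $d\ge3$, and let $T,T'$ be different trees, each consisting of a single infinite branch. In Section \ref{sec4} we have $J(T)\cup J(T')=J(T\cap T')=:J$, hence
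$$ \mu_J\le\mu_{J(T)}+\mu_{J(T')}\le2\mu_J. $$
Since $T\cap T'$ is finite, Theorem \ref{T4}(a) and Lemma \ref{L3}(a) show that $\varphi_T+\varphi_{T'}\notin\Sc_C$, whereas $\varphi_T,\varphi_{T'}\in\Sc_C$. In the same way, (\ref{1.1}) can be solvable for two smooth positive functions and unsolvable for their sum.

Second, a boundary condition changes the nature of the problem. If $C$ has interior points, the $C$-asymptotic sets correspond to the continuous convex functions on $\cl\Omega$ that vanish on $\bd\Omega$, and they are determined by their surface area measures on $\Omega_C$ (see \cite{SZ24}). These measures are thus the image of a Polish space under a continuous injective map. By the Lusin--Souslin theorem \cite[(15.1)]{Kec95}, they form a Borel set. So the obstruction found here does not affect the question for $C$-asymptotic sets posed in \cite{Sch21}.

Third, Section \ref{sec5} needs two independent functionals vanishing on an edge of $\cl\Omega$. We do not know whether $\Sc_C$ is a Borel set when $C$ is a polyhedral cone with interior points in $\R^3$.

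\end{document}
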